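\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\Coo}{\widehat{\CC}}
\newcommand{\dd}{\mathbf{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Holomorphic motions, dimension and Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the dimension of the limit set of a Kleinian group under quasiconformal deformation. We show that the bounds of Astala and Smirnov improve exponentially in this setting: for $K\ge2$, a deformation with dilatation $K$ of a finitely generated Fuchsian group has a limit set of dimension at most $2-c/\log^2K$, where $c$ is an absolute constant. This order is sharp. We also disprove the conjecture that, for an acylindrical $3$-manifold, the dimension is least when the convex core has totally geodesic boundary. The dimension there can be arbitrarily close to $2$, while that of another structure on the same manifold stays below an absolute constant smaller than $2$.
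\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Throughout, $\DD$ is the unit disk, $\HH$ is hyperbolic $3$-space, and $\Coo$ is its sphere at infinity. A \emph{Kleinian group} is a discrete subgroup $\Gamma$ of $\mathrm{PSL}_2(\CC)$. Its limit set is denoted by $\Lambda(\Gamma)$, and the critical exponent of its Poincar\'e series by $\delta(\Gamma)$. For non-elementary geometrically finite groups, $\delta(\Gamma)$ is the Hausdorff dimension of $\Lambda(\Gamma)$. A map is \emph{$k$-quasiconformal} if its Beltrami coefficient is bounded by $k<1$, and we always put $K:=(1+k)/(1-k)$.

\begin{definition}\label{D:motion}
A \emph{holomorphic motion of $\Gamma$} is a family $(f_\lambda)_{\lambda\in\DD}$ of homeomorphisms of $\Coo$ such that:
\begin{enumerate}[(i)]
\item $f_0$ is the identity;
\item $\lambda\mapsto f_\lambda(z)$ is holomorphic for every $z\in\Coo$;
\item $\Gamma_\lambda:=f_\lambda\Gamma f_\lambda^{-1}$ is a Kleinian group for every $\lambda\in\DD$.
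\end{enumerate}
Its \emph{dimension function} is $d(\lambda):=\delta(\Gamma_\lambda)$.
\end{definition}

Each $f_\lambda$ is then $|\lambda|$-quasiconformal. Conversely, a $\Gamma$-invariant Beltrami coefficient $\mu$ with $\|\mu\|_\infty\le1$ generates a holomorphic motion of $\Gamma$, in which $f_\lambda$ has coefficient $\lambda\mu$.

For holomorphic motions of arbitrary sets, the variation of dimension was studied by Fuhrer, Ransford and Younsi \cite{FRY23}. They proved that the reciprocal of the packing dimension is \emph{inf-harmonic}, that is, a lower envelope of positive harmonic functions, and that every inf-harmonic function bounded below by $1/2$ occurs. (The corresponding statement for Hausdorff dimension is false \cite{RY26}.) Their method recovers Astala's distortion theorem \cite{As94}, according to which $1/\dim-1/2$ changes by a factor of at most $K$. It also recovers Smirnov's bound \cite{Sm10}
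\begin{equation}\label{E:Smirnov}
1+k^2=2-\frac{4K}{(K+1)^2}
\end{equation}
for the dimension of a $k$-quasicircle.

Limit sets are among the main examples of sets that move holomorphically, and we take up two problems about them. How fast can their dimension approach $2$? And where is it smallest?

Our first result shows that, for groups, the dependence on $K$ is only logarithmic.

\begin{theorem}\label{T:distortion}
There is an absolute constant $C$ with the following property. Let $\Gamma$ and $\Gamma'$ be torsion-free Kleinian groups that are conjugate by a $k$-quasiconformal homeomorphism of $\Coo$. If $\delta(\Gamma)<2$, then
\[
\frac{1}{\sqrt{2-\delta(\Gamma')}}\le C\Bigl(\frac{1}{2-\delta(\Gamma)}+\log K\Bigr).
\]
\end{theorem}

The groups need not be finitely generated. One consequence is that the converse theorem of \cite{FRY23} fails for groups: for instance, $1/d-1/2$ is never a positive multiple of a Poisson kernel. Another is the following counterpart of \eqref{E:Smirnov}.

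\begin{theorem}\label{T:quasiFuchsian}
Let $D_F(k)$ be the supremum of $\dim_H\Lambda(\Gamma')$ over all Kleinian groups $\Gamma'$ that are $k$-quasiconformally conjugate to a finitely generated Fuchsian group. There are absolute constants $c_1,c_2>0$ such that
\[
\frac{c_1}{\log^2K}\le 2-D_F(k)\le\frac{c_2}{\log^2K}\qquad(K\ge2).
\]
\end{theorem}

For closed surfaces of genus $g$, a lower bound of order $1/(g\log K)^2$ follows from the eigenvalue estimate of Burger and Canary \cite{BC94} and the known bounds for the volume of the convex core \cite{Br03,KM18}. What is new is that the constant does not depend on the group. The best such bounds that we know of are \eqref{E:Smirnov} and its refinements, and these give order $1/K$. For the behaviour as $k\to0$, see \cite{AIPP15,Iv15}. The upper bound in Theorem~\ref{T:quasiFuchsian} comes from standard examples.

We now come to the second problem. By a theorem of R.~Bowen \cite{Bo79}, the limit set of a quasi-Fuchsian closed surface group has least dimension exactly when it is a round circle. There is a second situation in which the deformation space has a distinguished round point.

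\begin{definition}\label{D:round}
A torsion-free Kleinian group $G$ is \emph{round} if the convex core of $\HH/G$ is a compact $3$-manifold with non-empty totally geodesic boundary.
\end{definition}

The limit set of a round group is a Sierpi\'nski carpet whose complementary components are round disks. The convex core is acylindrical, and by Mostow rigidity the round structure is unique among the quasiconformal deformations of $G$. A conjecture going back to the work of Bishop and Jones \cite{BJ97} and of Canary, Minsky and Taylor \cite{CMT99} asserts that the round structure minimizes the dimension of the limit set. The analogous assertion for the volume of the convex core was proved by Storm \cite{St07}. We show that the conjecture is false, both globally and locally.

\begin{theorem}\label{T:round}
There is an absolute constant $\delta_*<2$ such that, for every $\epsilon>0$, some round group $G$ has the following properties:
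\begin{enumerate}[\normalfont(i)]
\item $\dim_H\Lambda(G)>2-\epsilon$;
\item $G$ is quasiconformally conjugate to a Kleinian group $G'$ such that $\dim_H\Lambda(G')<\delta_*$;
\item some holomorphic motion of $G$ has a dimension function with non-zero gradient at $\lambda=0$.
\end{enumerate}
\end{theorem}

This is deduced from an approximation theorem. It says that, near dimension $2$, round groups can imitate the dimension functions of groups that are far from round. Let $W$ be the group generated by the reflections in the faces of a regular right-angled dodecahedron in $\HH$.

\begin{theorem}\label{T:approx}
There is an absolute constant $\delta_0\in(1,2)$ with the following property. Let $\Gamma\subset W$ be a non-elementary, torsion-free, convex cocompact Kleinian group with $\Lambda(\Gamma)\ne\Coo$. Then there are round groups $G_n$ such that, for each $\Gamma$-invariant Beltrami coefficient $\mu$ with $\|\mu\|_\infty\le1$, there are $G_n$-invariant coefficients $\mu_n$ with $\|\mu_n\|_\infty\le1$ and
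\[
d(t)\le\liminf_{n\to\infty}d_n(t)\le\limsup_{n\to\infty}d_n(t)\le\max\{d(t),\delta_0\}\qquad(-1<t<1).
\]
Here $d$ and $d_n$ are the dimension functions of the motions of $\Gamma$ and $G_n$ generated by $\mu$ and $\mu_n$.
\end{theorem}

In both parts of the paper, dimension is bounded from above by constructing a bounded vector field with positive divergence. Background material is collected in \S\ref{S:background}. In \S\ref{S:cocycle} we study how the volume of an ideal tetrahedron changes under a holomorphic motion, and in \S\ref{S:distortion} we deduce Theorems~\ref{T:distortion} and~\ref{T:quasiFuchsian}. The estimates for right-angled polyhedra in \S\ref{S:polyhedra} lead to the proofs of Theorems~\ref{T:approx} and~\ref{T:round} in \S\ref{S:approx} and \S\ref{S:round}. Two questions are raised in \S\ref{S:conclusion}.

\section{Dimension and deformations of Kleinian groups}\label{S:background}

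We recall here the standard facts that will be used. General references are \cite{Ah06} for quasiconformal maps and \cite{Mas88} for Kleinian groups.

\subsection{The bottom of the spectrum}

Let $\Gamma$ be a discrete group of isometries of $\HH$, possibly containing reflections. A \emph{test function} for $\Gamma$ is a $\Gamma$-invariant Lipschitz function whose support is compact modulo $\Gamma$. Set
\[
\sigma(\Gamma):=\inf_u\frac{\int_{\HH/\Gamma}|\nabla u|^2}{\int_{\HH/\Gamma}u^2},
\]
where $u$ runs over the non-zero test functions. None of $\sigma(\Gamma)$, $\delta(\Gamma)$, $\Lambda(\Gamma)$ changes on passing to a subgroup of finite index. The next theorem is due to Sullivan \cite{Su84,Su87}.

\begin{theorem}\label{T:Sullivan}
We have $\sigma(\Gamma)=\delta(\Gamma)(2-\delta(\Gamma))$ if $\delta(\Gamma)\ge1$, and $\sigma(\Gamma)=1$ otherwise. If $\Gamma$ is non-elementary and geometrically finite, then $\dim_H\Lambda(\Gamma)=\delta(\Gamma)$. If it is convex cocompact, then this is also the packing dimension of $\Lambda(\Gamma)$.
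\end{theorem}

In particular,
\begin{equation}\label{E:sigmadelta}
\tfrac12\bigl(2-\delta(\Gamma)\bigr)\le\sigma(\Gamma)\le2\bigl(2-\delta(\Gamma)\bigr).
\end{equation}
We also need Buser's inequality for non-compact manifolds \cite[\S7]{Bu82}, which bounds $\sigma(\Gamma)$ by a multiple of the Cheeger constant. By the coarea formula, it can be stated as follows.

\begin{theorem}\label{T:Buser}
There is an absolute constant $C$ such that, for every torsion-free Kleinian group $\Gamma$ and every test function $u$,
\[
\sigma(\Gamma)\int_{\HH/\Gamma}|u|\le C\int_{\HH/\Gamma}|\nabla u|.
\]
\end{theorem}

\subsection{Visual measure}

For $x\in\HH$ and $\xi\in\Coo$, let $e_\xi(x)$ be the unit vector at $x$ pointing towards $\xi$. The \emph{visual measure} $\omega_x$ is the probability measure on $\Coo$ under which $e_\xi(x)$ is uniformly distributed. Fix a base point $o$, and write $d\omega_x(\xi)=p_\xi(x)\,d\omega_o(\xi)$. The Poisson kernel $p_\xi$ is harmonic, and $\nabla p_\xi=2p_\xi e_\xi$. Hence $x\mapsto\omega_x(E)$ is harmonic for each Borel set $E$, and
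\begin{equation}\label{E:gradient}
\nabla\omega_x(E)=2\int_Ee_\xi(x)\,d\omega_x(\xi),
\qquad|\nabla\omega_x(E)|\le2\omega_x(E).
\end{equation}

\subsection{Quasiconformal deformations}

If $\|\mu\|_\infty<1$, then $f^\mu$ denotes the quasiconformal homeomorphism with coefficient $\mu$ that fixes $0,1,\infty$. It conjugates a group of isometries to another such group if and only if the field of ellipses defined by $\mu$ is invariant. If $\|\mu_n\|_\infty\le k<1$ and $\mu_n\to\mu$ in measure, then $f^{\mu_n}\to f^\mu$ uniformly on $\Coo$.

Let $\|\mu\|_\infty\le1$ and $f_t:=f^{t\mu}$, where $0\le t<1$. The Beltrami coefficient of $f_{t+s}\circ f_t^{-1}$ is $s\nu_t+O(s^2)$, where
\begin{equation}\label{E:nu}
\|\nu_t\|_\infty\le\frac1{1-t^2}.
\end{equation}
The function $\nu_t$ is the $\overline\partial$-derivative of the velocity field $\dot f_t\circ f_t^{-1}$, so it depends weak*-continuously on $t$. It is $f_t\Gamma f_t^{-1}$-invariant whenever $\mu$ is $\Gamma$-invariant. Finally, if $g_s$ fixes $0,1,\infty$ and has coefficient $s\nu+O(s^2)$, then by \cite[Chapter~V]{Ah06},
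\begin{equation}\label{E:variation}
\frac{d}{ds}\Big|_{s=0}g_s(z)=\frac{z(1-z)}{\pi}\int_\CC\frac{\nu(\zeta)\,dm(\zeta)}{\zeta(\zeta-1)(\zeta-z)},
\end{equation}
where $m$ is area measure.

Convex cocompactness is preserved by quasiconformal conjugacy. By Marden's stability theorem \cite{Ma74}, representations converging to a torsion-free convex cocompact one are eventually conjugate to it by $k_n$-quasiconformal maps with $k_n\to0$. This gives the following fact.

\begin{proposition}\label{P:stability}
Let $\Gamma$ be a torsion-free convex cocompact Kleinian group. Let $\mu_n$ and $\mu$ be $\Gamma$-invariant, with $\|\mu_n\|_\infty\le k<1$ and $\mu_n\to\mu$ a.e. Then the critical exponent of $f^{\mu_n}\Gamma(f^{\mu_n})^{-1}$ tends to that of $f^{\mu}\Gamma(f^{\mu})^{-1}$.
\end{proposition}

\section{The volume cocycle}\label{S:cocycle}

Write $\Vol(\xi_0,\xi_1,\xi_2,\xi_3)$ for the signed volume of the geodesic tetrahedron with the given vertices in $\HH\cup\Coo$. We orient $\HH$ so that $\Vol(\infty,0,1,z)$ is the Bloch--Wigner dilogarithm $\mathcal D(z)$. Its differential is
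\begin{equation}\label{E:dilog}
d\mathcal D=\log|z|\,d\arg(1-z)-\log|1-z|\,d\arg z.
\end{equation}
For a function $b$ of three distinct points of $\Coo$, put
\[
\dd b(\xi_0,\xi_1,\xi_2,\xi_3):=b(\xi_1,\xi_2,\xi_3)-b(\xi_0,\xi_2,\xi_3)+b(\xi_0,\xi_1,\xi_3)-b(\xi_0,\xi_1,\xi_2).
\]

\begin{definition}\label{D:primitive}
A \emph{primitive} for a Kleinian group $\Gamma$ is a bounded $\Gamma$-invariant Borel function $b$ such that $\dd b=\Vol$ on all quadruples of distinct points of $\Coo$. We let $\beta(\Gamma)\in[0,\infty]$ be the infimum of $\sup|b|$ over all primitives.
\end{definition}

The first proposition relates $\beta$ to the spectrum. In qualitative form, the link between the bounded volume class and the Cheeger constant is known from the work of Soma \cite{So97} and of Kim and Kim \cite{KK15}. The passage from forms to bounded cochains is the one used by Barge and Ghys \cite{BG88}.

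\begin{proposition}\label{P:spectrum}
There is an absolute constant $C$ such that, for every torsion-free Kleinian group $\Gamma$,
\[
\frac{1}{C\sqrt{\sigma(\Gamma)}}\le\beta(\Gamma)\le\frac{C}{\sigma(\Gamma)}.
\]
\end{proposition}

\begin{proof}
For the upper bound we may assume that $\sigma(\Gamma)>0$. By Theorem~\ref{T:Buser}, the functional $\nabla u\mapsto-\int u$ has norm at most $C/\sigma(\Gamma)$ on a subspace of the integrable vector fields on $\HH/\Gamma$. The Hahn--Banach theorem yields a $\Gamma$-invariant measurable vector field $X$ on $\HH$ such that $|X|\le C/\sigma(\Gamma)$ and $\dv X=1$ in the sense of distributions.

Apply to $X$ the Hodge heat operator at time $1$. This operator commutes with isometries and with the divergence, and it is bounded on $L^\infty$, because the Ricci curvature is bounded below. After changing $C$, we may therefore suppose that $X$ is smooth.

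Let $b(\xi_0,\xi_1,\xi_2)$ be the flux of $X$ through the oriented ideal triangle with these vertices. Then $b$ is invariant, and $|b|\le\pi\sup|X|$. Apply the divergence theorem to an ideal tetrahedron whose cusps have been cut off by horospheres. As the horospheres recede, the areas of the cuts tend to zero, and we obtain $\dd b=\Vol$. This proves the upper bound.

For the lower bound, let $b$ be a primitive, and define
\[
Y:=\iiint b(\xi_0,\xi_1,\xi_2)\,p_{\xi_0}\,\nabla p_{\xi_1}\times\nabla p_{\xi_2}\;d\omega_o^3
=4\iiint b\;e_{\xi_1}\times e_{\xi_2}\;d\omega_x^3.
\]
This is a smooth $\Gamma$-invariant vector field. We have $|Y|\le4\sup|b|$, and
\begin{equation}\label{E:divY}
\dv Y(x)=8\iiint b(\xi_0,\xi_1,\xi_2)\det(e_{\xi_0},e_{\xi_1},e_{\xi_2})\,d\omega_x^3.
\end{equation}

Fix $x$, and put $b_x(\xi_0,\xi_1,\xi_2):=\Vol(x,\xi_0,\xi_1,\xi_2)$. Then $\dd b_x=\Vol$, so $\dd(b-b_x)=0$. On freezing the first variable in this identity, we see that $b-b_x$ is a.e.\ a sum of three bounded functions, each depending on only two of the variables. Since $\int e_\xi\,d\omega_x=0$, such functions contribute nothing to \eqref{E:divY}. So we may replace $b$ by $b_x$ there.

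Now $b_x$ has the same sign as the determinant. Hence $\dv Y(x)$ is a positive number $a$, and by homogeneity $a$ is an absolute constant. For every test function $u$, it follows that
\[
a\int u^2=-\int Y\cdot\nabla(u^2)\le8\sup|b|\;\|u\|_2\|\nabla u\|_2.
\]
Thus $\sqrt{\sigma(\Gamma)}\ge a/(8\sup|b|)$.
\end{proof}

The bounded volume class is known to be a quasiconformal invariant, see e.g.\ \cite{Fa20}. The key to Theorem~\ref{T:distortion} is that the norm of a primitive changes \emph{additively}, at a universal rate. To prove this we use an explicit formula. For distinct $a,b,c\in\Coo$, define
\[
\phi_{ab}(\zeta):=\Bigl(\frac1{\zeta-a}-\frac1{\zeta-b}\Bigr)^2,
\qquad
\ell_{ab}^c(\zeta):=\log\Bigl|\frac{(\zeta-a)(c-b)}{(\zeta-b)(c-a)}\Bigr|,
\]
with the usual conventions at $\infty$, and set
\[
\psi_{abc}:=\phi_{ab}\,\ell_{ab}^c+\phi_{bc}\,\ell_{bc}^a+\phi_{ca}\,\ell_{ca}^b.
\]
For every M\"obius map $g$ we have
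\begin{equation}\label{E:natural}
(\psi_{g(a)g(b)g(c)}\circ g)\,(g')^2=\psi_{abc}.
\end{equation}

\begin{lemma}\label{L:psi}
The integral $I:=\int_\CC|\psi_{abc}|\,dm$ is finite and independent of $a,b,c$. If $g_s$ is a family of quasiconformal maps with $g_0=\mathrm{id}$ and with Beltrami coefficients $s\nu+O(s^2)$, then
\[
\frac{d}{ds}\Big|_{s=0}\Vol\bigl(g_s(\xi_0),\dots,g_s(\xi_3)\bigr)=\frac1{2\pi}\Im\int_\CC\nu\;\dd\psi(\xi_0,\dots,\xi_3)\,dm.
\]
\end{lemma}

\begin{proof}
By \eqref{E:natural}, we may take $(a,b,c)=(\infty,0,1)$ and $(\xi_0,\dots,\xi_3)=(\infty,0,1,z)$. We may also assume that $g_s$ fixes $0,1,\infty$. Write $p:=1/\zeta$, $q:=1/(\zeta-1)$ and $r:=1/(\zeta-z)$. Then
\[
\psi_{\infty01}=(q^2-2pq)\log|\zeta|-(p^2-2pq)\log|\zeta-1|.
\]
This is $O(|\zeta|^{-1}\log(1/|\zeta|))$ as $\zeta\to0$, so it is integrable near $0$. By \eqref{E:natural} and cyclic symmetry, it is also integrable near $1$ and $\infty$. Thus $I<\infty$.

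In $\dd\psi$, each $\phi_{ab}$ occurs twice, and the dependence of its coefficient on $\zeta$ cancels. What remains is
\begin{align*}
\dd\psi(\infty,0,1,z)
&=\bigl(p^2+(q-r)^2\bigr)\log|z|-\bigl(q^2+(p-r)^2\bigr)\log|1-z|\\
&\qquad+\bigl(r^2+(p-q)^2\bigr)\log\Bigl|\frac{1-z}{z}\Bigr|\\
&=2q(p-r)\log|z|-2p(q-r)\log|1-z|\\
&=-2pqr\,S(z),
\end{align*}
where $S(z):=z\log|z|+(1-z)\log|1-z|$. On the other hand, \eqref{E:dilog} says that
\[
d\mathcal D=-\Im\Bigl(\frac{S(z)}{z(1-z)}\,dz\Bigr).
\]
By \eqref{E:variation}, the derivative of $\mathcal D(g_s(z))$ at $s=0$ is therefore $-\frac1\pi\Im\bigl(S(z)\int\nu\,pqr\,dm\bigr)$. The two expressions agree.
\end{proof}

\begin{proposition}\label{P:Lipschitz}
If the Kleinian groups $\Gamma$ and $\Gamma'$ are $k$-quasiconformally conjugate, then
\[
\beta(\Gamma')\le\beta(\Gamma)+\frac{I}{4\pi}\log K.
\]
\end{proposition}

\begin{proof}
After a M\"obius conjugation, we have $\Gamma'=f_k\Gamma f_k^{-1}$, where $f_t=f^{t\mu}$ and $\mu$ is $\Gamma$-invariant with $\|\mu\|_\infty\le1$. Let $\nu_t$ be as in \eqref{E:nu}. Given a primitive $b$ for $\Gamma$, define $b'$ on triples by
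\[
b'(f_k(\xi)):=b(\xi)+\frac1{2\pi}\int_0^k\Bigl(\Im\int_\CC\nu_t\,\psi_{f_t(\xi)}\,dm\Bigr)dt
\qquad\bigl(\xi=(\xi_0,\xi_1,\xi_2)\bigr).
\]
The inner integral is continuous in $(t,\xi)$. By \eqref{E:natural} and the invariance of $\nu_t$, it is unchanged when $\xi$ is moved by an element of $\Gamma$. Hence $b'$ is $\Gamma'$-invariant. For a quadruple $\xi$, Lemma~\ref{L:psi} gives
\[
\dd b'(f_k(\xi))=\Vol(\xi)+\int_0^k\frac{d}{dt}\Vol(f_t(\xi))\,dt=\Vol(f_k(\xi)).
\]
So $b'$ is a primitive for $\Gamma'$. Finally, by \eqref{E:nu},
\[
\sup|b'|\le\sup|b|+\frac I{2\pi}\int_0^k\frac{dt}{1-t^2}=\sup|b|+\frac{I}{4\pi}\log K.\qedhere
\]
\end{proof}

\section{Proofs of Theorems~\ref{T:distortion} and~\ref{T:quasiFuchsian}}\label{S:distortion}

\begin{proof}[Proof of Theorem~\ref{T:distortion}]
Propositions~\ref{P:spectrum} and~\ref{P:Lipschitz} give
\[
\frac1{C\sqrt{\sigma(\Gamma')}}\le\beta(\Gamma')\le\beta(\Gamma)+\frac I{4\pi}\log K\le\frac{C}{\sigma(\Gamma)}+\frac I{4\pi}\log K.
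\]
It remains to apply \eqref{E:sigmadelta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:quasiFuchsian}]
A finitely generated Fuchsian group has critical exponent at most $1$, and it has a torsion-free subgroup of finite index. Its quasiconformal conjugates are geometrically finite. The lower bound thus follows from Theorems~\ref{T:distortion} and~\ref{T:Sullivan}.

For the upper bound, fix a closed Riemann surface $X$ of genus $2$ and a pseudo-Anosov mapping class $\varphi$. Let $\Gamma_n$ be the quasi-Fuchsian group that simultaneously uniformizes $\varphi^{-n}X$ and $\varphi^nX$, and let $M_n$ be its convex core. Then $\Gamma_n$ is conjugate to the Fuchsian group $\Gamma_0$ with dilatation at most $K_0^n$, for some fixed $K_0$. We use three known facts, in which the constants do not depend on $n$:
\begin{itemize}
\item the volume of $M_n$ is at least $cn$ for large $n$ \cite{BB16};
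\item the injectivity radius of $\HH/\Gamma_n$ is bounded below \cite{Mi01};
\item every point of $M_n$ lies within bounded distance of a pleated surface in $M_n$ that is a homotopy equivalence (Thurston's filling theorem, see \cite{Ca96}).
\end{itemize}
By the second fact, these pleated surfaces have bounded diameter.

Let $\alpha$ be a shortest path between the two components of $\partial M_n$, and let $l$ be its length. Each of the pleated surfaces meets $\alpha$, so $M_n$ lies in a bounded neighbourhood of $\alpha$. Its volume is therefore $O(l+1)$, and so $l\ge c'n$ for large $n$.

Let $u$ be the distance to the complement of $M_n$. Then $\int|\nabla u|^2=O(l)$. Also $u\ge l/3$ on the middle third of $\alpha$, so the bound on the injectivity radius gives $\int u^2\ge c''l^3$. Hence $\sigma(\Gamma_n)=O(1/n^2)$. Taking $n=\lfloor\log K/\log K_0\rfloor$ and using \eqref{E:sigmadelta}, we get the upper bound for large $K$. For bounded $K$ it is trivial.
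\end{proof}

\section{Right-angled polyhedra}\label{S:polyhedra}

By a \emph{right-angled polyhedron} we mean a set $P=\HH\setminus\bigcup_iO_i$ with non-empty interior, where $(O_i)$ is a non-empty, locally finite family of open half-spaces, any two of which are either disjoint or bounded by orthogonal planes. We call the $O_i$ the \emph{outer half-spaces} of $P$, and their open disks at infinity its \emph{outer disks}. The complement in $\Coo$ of the outer disks is denoted by $P_\infty$. The reflections in the planes $\partial O_i$ generate a discrete group $W_P$ with fundamental domain $P$, see \cite{Vi85}.

Let $y\notin P$, and let $x$ be the point of $P$ nearest to $y$. The direction from $x$ to $y$ is a non-negative combination of the outward normals to the faces through $x$, and these normals are orthonormal. One of the coefficients is at least $1/\sqrt3$, and so
\begin{equation}\label{E:nearest}
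\sinh\dist(y,P)\le\sqrt3\,\sup_i\sinh\dist(y,\HH\setminus O_i).
\end{equation}

\begin{definition}\label{D:open}
A right-angled polyhedron $P$ is \emph{$L$-open} if every point of $\partial P$ lies within distance $L$ of a half-space contained in $P$.
\end{definition}

We put $\kappa:=1/(1+e^{2L})$. This is the visual measure of a half-space at distance $L$. The inward normal derivative on the faces of $P$ is written $\partial_n$.

\begin{lemma}\label{L:flux}
Let $P$ be $L$-open, and let $h(x):=\omega_x(P_\infty)$. Then $\partial_nh\ge2\kappa^2$ on every face of $P$.
\end{lemma}

\begin{proof}
Let $x$ lie on a face with inward normal $n$. Under $\omega_x$, the function $\xi\mapsto e_\xi\cdot n$ is uniformly distributed on $[-1,1]$. It is non-negative on $P_\infty$, and $\omega_x(P_\infty)\ge\kappa$. So its integral over $P_\infty$ is at least $\int_0^{2\kappa}s\,ds/2=\kappa^2$. Now apply \eqref{E:gradient}.
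\end{proof}

The next lemma controls the effect on the spectrum of adjoining reflections to a group. The use of the Neumann problem on a polyhedron, and of flows to estimate it, follows Phillips and Sarnak \cite{PS85} and Doyle \cite{Do88}.

\begin{lemma}\label{L:spectral}
Let $\Gamma$ be a non-elementary torsion-free Kleinian group, and let $H$ be the convex hull of $\Lambda(\Gamma)$. Let $P$ be a $\Gamma$-invariant $L$-open polyhedron whose outer half-spaces are at distance at least $T+1$ from $H$, where $T>0$. Then the group $\widehat\Gamma$ generated by $\Gamma$ and $W_P$ satisfies
\[
\sigma(\widehat\Gamma)\ge\min\{\sigma(\Gamma),c(L)\}-\frac{\pi^2}{4T^2},
\qquad\text{where }c(L):=\frac1{4(1+\kappa^{-2})^2}.
\]
\end{lemma}

\begin{proof}
We have $\widehat\Gamma=W_P\rtimes\Gamma$, so integrals over $\HH/\widehat\Gamma$ are integrals over $P/\Gamma$. Put $\rho:=\dist(\cdot,H)$. Since $H$ is convex, $\nabla\rho$ is locally Lipschitz outside $H$, and $\Delta\rho\ge2\tanh\rho$ a.e.\ there. In particular $\Delta\rho\ge1$ where $\rho\ge1$.

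Let $\theta$ be the function of $\rho$ that equals $0$ for $\rho\le1$, equals $\pi/2$ for $\rho\ge T+1$, and is linear in between. Given a test function $u$ for $\widehat\Gamma$, set $u_1:=u\cos\theta$ and $u_2:=u\sin\theta$ on $P$. Then
\begin{equation}\label{E:split}
u_1^2+u_2^2=u^2,
\qquad
|\nabla u_1|^2+|\nabla u_2|^2\le|\nabla u|^2+\frac{\pi^2}{4T^2}u^2.
\end{equation}
The function $u_1$ vanishes on $\partial P$. Extended by zero, it is a test function for $\Gamma$, so $\int|\nabla u_1|^2\ge\sigma(\Gamma)\int u_1^2$.

To treat $u_2$, consider the $\Gamma$-invariant field $X:=\nabla\rho+\nabla h/(2\kappa^2)$, with $h$ as in Lemma~\ref{L:flux}. On the support of $u_2$ we have $\dv X\ge1$ and $|X|\le1+\kappa^{-2}$. By that lemma, the outward normal component of $X$ is non-positive on $\partial P$. The divergence theorem gives
\[
\int u_2^2\le\int u_2^2\dv X\le-\int X\cdot\nabla(u_2^2)\le2(1+\kappa^{-2})\|u_2\|_2\|\nabla u_2\|_2.
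\]
Thus $\int|\nabla u_2|^2\ge c(L)\int u_2^2$. Adding the two estimates and using \eqref{E:split} completes the proof.
\end{proof}

We shall apply this lemma after a deformation with very large dilatation, and $L$ must not be allowed to grow. The next two lemmas take care of this.

\begin{lemma}\label{L:orbit}
Let $P$ be $L$-open, and let $E\subset P_\infty$ be an open subset of $\Coo$. If $\omega_x(E)\le\eta$ for all $x\in\partial P$, then
\[
\omega_x(W_PE)\le(1+\kappa^{-2})\eta\qquad(x\in\partial P).
\]
\end{lemma}

\begin{proof}
On $P$, define the non-negative harmonic function
\[
v(x):=\omega_x(E)+\eta\kappa^{-2}(1-h(x)).
\]
By \eqref{E:gradient} and Lemma~\ref{L:flux}, we have $\partial_nv\le2\eta-2\eta=0$ on the faces of $P$. Extend $v$ to a continuous $W_P$-invariant function on $\HH$. Green's formula, applied in each translate of $P$, shows that $\int\nabla v\cdot\nabla\chi\ge0$ for every smooth compactly supported $\chi\ge0$. So $v$ is superharmonic.

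The half-space over any disk in $E$ is contained in $P$. Hence $\liminf v\ge1$ at every point of $E$, and by invariance at every point of $W_PE$. By the minimum principle, $v(x)\ge\omega_x(F)$ for every compact $F\subset W_PE$. Therefore $v(x)\ge\omega_x(W_PE)$, and the result follows.
\end{proof}

Suppose that a quasiconformal map $f$ conjugates $W_P$ to a group of isometries. Then it conjugates reflections to reflections, so it takes the outer disks of $P$ to round disks. Disjoint disks remain disjoint. Orthogonal circles remain orthogonal, because the corresponding reflections commute. If $P_\infty$ has interior points, then the image disks are therefore the outer disks of a right-angled polyhedron. We denote it by $P^f$, and note that $W_{P^f}=fW_Pf^{-1}$.

\begin{lemma}\label{L:transfer}
Given $k<1$ and $L$, there is $\epsilon>0$ with the following property. Let $P$ be $L$-open, and let $f$ be a $k$-quasiconformal map conjugating $W_P$ to a group of isometries. Suppose that the Beltrami coefficient of $f$ vanishes outside a set $S$ with $\omega_x(S)\le\epsilon$ for all $x\in\partial P$. Then $P^f$ is $(L+1)$-open.
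\end{lemma}

\begin{proof}
If not, there are $P_n,f_n,S_n$ as in the statement, with $\epsilon=1/n$, and points $x_n$ on the boundary of $P_n':=P_n^{f_n}$ at which the condition for $(L+1)$-openness fails. We work in the ball model. Composing $f_n$ with M\"obius maps on both sides, and moving the polyhedra accordingly, we may suppose that $x_n$ is the centre $o$ and that $f_n$ fixes three given points. The maps $f_n$ are then equicontinuous.

Since $o\in\partial P_n'$, the complement of each outer disk of $P_n'$ contains a hemisphere, and one of these disks is bounded by a great circle. By equicontinuity, the complements of the outer disks of $P_n$ have diameters bounded below, and so does one of their boundary circles. Thus $o$ is within bounded distance of the complement of every outer half-space of $P_n$, and also of the boundary plane of one of them. By \eqref{E:nearest}, $\dist(o,\partial P_n)$ is bounded.

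It now follows from \eqref{E:gradient} that $\omega_o(S_n)\to0$. So the Beltrami coefficients of the $f_n$ tend to zero in measure, and $f_n$ tends uniformly to the identity. With this information, the argument of the preceding paragraph gives $\dist(o,\partial P_n)\to0$.

Hence $P_n$ contains a half-space whose distance from $o$ is at most $L+1/2$, for large $n$. The image of its disk under $f_n$ lies in $(P_n')_\infty$, and it contains a disk of almost the same size. The half-space over the latter disk lies in $P_n'$, and for large $n$ it is within distance $L+1$ of $o$. This is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{T:approx}}\label{S:approx}

We shall enlarge $\Gamma$ by reflections in very small circles, leaving untouched a family of disks that fills most of the sphere. Extending a Kleinian group by reflections is an idea of Brooks \cite{Bro86}. Taking convex hulls in a right-angled tessellation is an idea of Scott \cite{Sc78}, developed further in \cite{ALR01}.

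A \emph{wall} is the plane of a reflection in $W$. The walls form a locally finite family, they cut $\HH$ into dodecahedra, and any two of them are disjoint or orthogonal. A \emph{wall disk} is a disk in $\Coo$ bounded by the circle at infinity of a wall.

\begin{lemma}\label{L:walls}
Every point of $\Coo$ is interior to arbitrarily small wall disks. Moreover, there is $r_0$ such that any point at distance at least $r_0$ from a closed convex set in $\HH$ is strictly separated from it by a wall.
\end{lemma}

\begin{proof}
A geodesic ray leaves every dodecahedron, so it crosses infinitely many walls transversally. By local finiteness, the disks that they cut off around the endpoint of the ray shrink to that point. This proves the first statement.

Consequently, for each unit vector $v$ at a point $x$, there is a wall that is crossed by the ray in direction $v$ and is at positive distance from the plane through $x$ orthogonal to $v$. These conditions are open in $v$, and the unit tangent bundle is compact modulo $W$. So the crossing can be made to occur before a fixed time $r_0$. Apply this to the ray from the nearest point of the convex set towards the given point.
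\end{proof}

Let $\Gamma$ be as in Theorem~\ref{T:approx}. Write $\Omega:=\Coo\setminus\Lambda(\Gamma)$, let $H$ be the convex hull of $\Lambda(\Gamma)$, and put $\rho:=\dist(\cdot,H)$. The set $\Omega$ has full measure, and $(\HH\cup\Omega)/\Gamma$ is compact.

Choose an open fundamental domain for $\Gamma$ in $\Omega$ whose boundary has measure zero. By Lemma~\ref{L:walls} and Vitali's theorem, it contains disjoint closed wall disks $B_1,B_2,\dots$ that cover almost all of it. Let $\mathcal B_n$ be the family of all $\Gamma$-translates of $B_1,\dots,B_n$. Shrink $B_1,\dots,B_n$ to concentric open disks with spherical radii multiplied by $n/(n+1)$, and let $E_n$ be the union of the $\Gamma$-translates of these smaller disks. The open sets $E_n$ increase to a set of full measure.

The main step is the following construction.

\begin{lemma}\label{L:heart}
There is an absolute constant $L$ such that, for each $n$, some $\Gamma$-invariant $L$-open polyhedron $P$ has the following properties:
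\begin{enumerate}[\normalfont(i)]
\item its outer half-spaces are at distance at least $n$ from $H$;
\item $E_n\subset P_\infty$, and $\omega_x(E_n)\le1/n$ for all $x\in\partial P$;
\item the group $\widehat\Gamma$ generated by $\Gamma$ and $W_P$ has a round subgroup of finite index.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R\ge n+2$ be large. Let $Q_R$ be the intersection of all closed half-spaces that are bounded by walls and contain the convex set $\{\rho\le R\}$. By Lemma~\ref{L:walls},
\[
\partial Q_R\subset\{R\le\rho\le R+r_0\}.
\]
A geodesic segment in this shell has length at most $L_0:=2r_0+8$. Indeed, by thinness of quadrilaterals, its midpoint is within distance $2$ either of $H$ or of the perpendicular from one of its endpoints to $H$. The first case is impossible. In the second, if the length is $l$, then $R\le R+r_0-l/2+4$.

Let $Q$ be obtained from $Q_R$ by removing the open half-spaces over the disks in $\mathcal B_n$. It is a $\Gamma$-invariant right-angled polyhedron and a union of dodecahedra, and $Q/\Gamma$ is compact. For $R$ large, each disk of $\mathcal B_n$ contributes a face of $Q$. We call these faces \emph{large}; they are pairwise disjoint. The other faces are \emph{small}. They lie in $\partial Q_R$, so they have diameter at most $L_0$, and their outer half-spaces are at distance at least $R$ from $H$.

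The non-trivial elements of $\Gamma$ have their axes in $H$, and their translation lengths are bounded below. So, for $R$ large, they move every point of $\{\rho\ge R\}$ by more than $L_0$. Each small face is then disjoint from its other $\Gamma$-translates.

Choose a maximal $\Gamma$-invariant family of pairwise disjoint faces that includes all the large ones. Call its members \emph{free}, and call the remaining faces \emph{mirrors}. By maximality, every mirror meets a free face. Let $P$ be the polyhedron whose outer half-spaces are those of the mirrors. Property (i) is clear.

\smallskip
\emph{The polyhedron is $L$-open.} For a subset $F$ of a free face, let $F^+$ be the union of the outward normal rays issuing from $F$. We claim that
\begin{equation}\label{E:funnels}
P=Q\cup\bigcup_{F\text{ free}}F^+.
\end{equation}
Suppose that the wall of a mirror enters the outer half-space of a free face $F$. Since it also meets $Q$, it meets the wall of $F$, necessarily at a right angle. So it is not crossed by any ray normal to $F$, and this shows that $F^+\subset P$.

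Conversely, let $y\in P\setminus Q$, and let $x$ be the nearest point of $Q$. The direction from $x$ to $y$ is a non-negative combination of the orthonormal outward normals at $x$. The coefficients of the mirrors vanish, because $y\in P$. At most one free face contains $x$, so $y\in F^+$ for that face $F$. This proves \eqref{E:funnels}.

Each free face is a union of regular right-angled pentagons. By \eqref{E:funnels}, every point of $\partial P$ therefore lies within distance $L_0$ of $\Pi^+$, for some pentagon $\Pi$ in a free face. Consider the point of $\Pi^+$ at height $t$ over $x\in\Pi$. There is a disk $\Delta\subset\Pi$ of radius $r=ce^{-t}$ whose centre $x'$ is within distance $e^{-t}$ of $x$, where $c$ is absolute. Define $t'$ by $\sinh t'\sinh r=1$, so that $t'=t+O(1)$. The half-space beyond the plane orthogonal to the ray over $x'$ at height $t'$ projects into $\Delta$, and so it lies in $\Pi^+$. Its distance from the given point is $O(1)$. Hence $P$ is $L$-open, with $L$ absolute.

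\smallskip
\emph{Property \textup{(ii)} holds for large $R$.} Keep $n$ fixed. Take $R_j\to\infty$, and for each $j$ take a mirror of the corresponding polyhedron, a point $x_j$ on it, and its outer half-space $O_j$. After translating by elements of $\Gamma$ and passing to a subsequence, we have $x_j\to\xi\in\Omega$.

The points $x_j$ avoid the open half-spaces over the disks of $\mathcal B_n$. So $\xi$ is not interior to any of these disks, and therefore $\xi\notin\overline{E_n}$. Since $\dist(O_j,H)\to\infty$, the half-spaces $O_j$ shrink to $\xi$ in the ball model. Thus their disks eventually miss $E_n$, and $\omega_x(E_n)\to0$ uniformly for $x\in\partial O_j$. As the mirrors were arbitrary, (ii) follows.

\smallskip
\emph{Property \textup{(iii)} holds.} The set $\widehat Q:=W_PQ$ is closed and connected. The faces of $Q$ through any point $x\in Q$ are mutually orthogonal, and at most one of them is free. Near $x$, the set $\widehat Q$ is the union of the images of $Q$ under the group generated by the reflections in the mirrors through $x$. So it is locally a ball or a half-ball. Thus $\widehat Q$ is convex, with non-empty totally geodesic boundary.

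The group $\widehat\Gamma\subset W$ acts cocompactly on $\widehat Q$. Let $G$ be its intersection with a torsion-free, orientation-preserving subgroup of finite index in $W$. Then $\widehat Q/G$ is a compact $3$-manifold with totally geodesic boundary, and it is the convex core of $\HH/G$. So $G$ is round.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:approx}]
Let $P_n$, $\widehat\Gamma_n$ and $G_n$ be the polyhedra and groups given by Lemma~\ref{L:heart}. With $c(\cdot)$ as in Lemma~\ref{L:spectral}, define $\delta_0\in(1,2)$ by
\[
\delta_0(2-\delta_0)=c(L+1).
\]

Let $\mu$ be given. The half-space over any disk in $E_n$ lies in $P_n$, so the sets $wE_n$ with $w\in W_{P_n}$ are pairwise disjoint. Define $\mu_n$ to be $\mu$ on $E_n$, transport it to each $wE_n$ by $w$, and set it equal to zero elsewhere. For real $t\in(-1,1)$, the field of ellipses defined by $t\mu_n$ is $\widehat\Gamma_n$-invariant. In particular, $\mu_n$ is invariant under both $G_n$ and $\Gamma$. Also $\|\mu_n\|_\infty\le1$, and $\mu_n\to\mu$ a.e.

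Fix $t\in(-1,1)$, and write
\[
f_n:=f^{t\mu_n},\qquad
\Gamma_n':=f_n\Gamma f_n^{-1},\qquad
\widehat\Gamma_n':=f_n\widehat\Gamma_nf_n^{-1},\qquad
P_n':=P_n^{f_n}.
\]
We have $d_n(t)=\delta(\widehat\Gamma_n')\ge\delta(\Gamma_n')$, and $\delta(\Gamma_n')\to d(t)$ by Proposition~\ref{P:stability}. This proves the first inequality of the theorem.

For the last inequality, Lemma~\ref{L:orbit} gives
\[
\omega_x(W_{P_n}E_n)\le(1+\kappa^{-2})/n\qquad(x\in\partial P_n).
\]
The maps $f_n$ are all $|t|$-quasiconformal. By Lemma~\ref{L:transfer}, the polyhedron $P_n'$ is $(L+1)$-open for large $n$.

By Lemma~\ref{L:heart}(i), each outer disk of $P_n$ is separated from $\Lambda(\Gamma)$ by a round annulus of modulus at least $n$ (the logarithm of the ratio of the radii). Its image under $f_n$ has modulus at least $n(1-|t|)/(1+|t|)$. By Teichm\"uller's theorem, the image contains a separating round annulus whose modulus is smaller by at most an absolute constant. So the distance from the outer half-spaces of $P_n'$ to the convex hull of $\Lambda(\Gamma_n')$ tends to infinity.

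We may now apply Lemma~\ref{L:spectral} to $\Gamma_n'$ and $P_n'$. It yields
\[
\sigma(\widehat\Gamma_n')\ge\min\{\sigma(\Gamma_n'),\,\delta_0(2-\delta_0)\}-o(1).
\]
By Theorem~\ref{T:Sullivan}, this means that $\limsup_nd_n(t)\le\max\{d(t),\delta_0\}$.
\end{proof}

\section{Proof of Theorem~\ref{T:round}}\label{S:round}

We shall apply Theorem~\ref{T:approx} to a Schottky group, that is, a free convex cocompact Kleinian group. We need two known results. The first is a consequence of a theorem of L.~Bowen \cite{Bo09}, see also \cite{LLR08}.

\begin{theorem}\label{T:free}
The fundamental group of a closed orientable hyperbolic $3$-manifold contains Schottky groups whose limit sets have dimension arbitrarily close to $2$.
\end{theorem}

The second comes from the thermodynamic formalism \cite{Bo72,BCLS15}.

\begin{theorem}\label{T:derivative}
Let $(\Gamma_t)$ be a real-analytic family of non-elementary torsion-free convex cocompact groups. Then $d(t):=\delta(\Gamma_t)$ is real-analytic, and
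\[
\frac{d'(0)}{d(0)}=-\lim_{T\to\infty}\frac1{\#\mathcal P_T}\sum_{\gamma\in\mathcal P_T}\frac{l_\gamma'(0)}{l_\gamma(0)}.
\]
Here $l_\gamma(t)$ is the length of the closed geodesic $\gamma$ in $\HH/\Gamma_t$, and $\mathcal P_T$ is the set of primitive closed geodesics with $l_\gamma(0)\le T$. As $T\to\infty$, these geodesics equidistribute with respect to a measure of full support in the non-wandering set of the geodesic flow.
\end{theorem}

\begin{lemma}\label{L:Schottky}
For each $\epsilon>0$ there is a Schottky group $\Gamma\subset W$ with $\delta(\Gamma)>2-\epsilon$, and a $\Gamma$-invariant coefficient $\mu$ with $\|\mu\|_\infty\le1$, whose dimension function satisfies $d'(0)<0$ along the real axis.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{T:free} to a subgroup of finite index in $W$. This gives a Schottky group $\Gamma_0\subset W$ with $\delta(\Gamma_0)>2-\epsilon$. After a change of coordinates, $\overline\DD$ lies in the interior of a fundamental domain for $\Gamma_0$. Choose a loxodromic element of $W$ with both fixed points in $\{|\zeta|<1/2\}$, and let $g$ be a high power of it. By Klein's combination theorem, $\Gamma:=\langle\Gamma_0,g\rangle$ is a Schottky group. The annulus $A:=\{1/2<|\zeta|<1\}$ is disjoint from its other translates, and it separates $\Lambda(\Gamma)$.

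Let $\mu$ be the invariant coefficient that equals $\zeta/\overline\zeta$ on $A$ and vanishes outside $\Gamma A$. If a primitive element $\gamma\in\Gamma$ has fixed points $a,b$, then the classical formula for the variation of a multiplier reads
\[
l_\gamma'(0)=\frac1\pi\Re\int_{(\Coo\setminus\{a,b\})/\langle\gamma\rangle}\mu\,\phi_{ab}\,dm.
\]
Split this integral over the translates of $A$, and pull each piece back to $A$. We obtain a sum of terms
\[
\frac1\pi\Re\int_A\frac{\zeta}{\overline\zeta}\,\phi_{a'b'}\,dm=(2\log2)\Re c_{-2},
\]
where $a',b'$ are the fixed points of a conjugate of $\gamma$, and $c_{-2}$ is the coefficient of $\zeta^{-2}$ in the Laurent series of $\phi_{a'b'}$ in $A$. If $A$ does not separate $a'$ from $b'$, then $c_{-2}=0$. If $|a'|\le1/2$ and $|b'|\ge1$, then
\[
\Re c_{-2}=\Re\frac{1+a'/b'}{1-a'/b'}\ge\frac13.
\]

Thus $l_\gamma'(0)\ge\frac23(\log2)N(\gamma)$, where $N(\gamma)$ is the number of times that the closed geodesic crosses the image of the plane over $\{|\zeta|=3/4\}$. The vectors that cross this plane transversally within unit time form an open set. It meets the non-wandering set, because $A$ separates $\Lambda(\Gamma)$. By equidistribution, the averages of $N(\gamma)/l_\gamma(0)$ over $\mathcal P_T$ have a positive lower limit. Theorem~\ref{T:derivative} now gives $d'(0)<0$.
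\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:round}]
Fix $\delta_*\in(\delta_0,2)$. We may assume that $2-\epsilon>\delta_0$. Let $\Gamma$ be the group of Lemma~\ref{L:Schottky}, and let $G_n$ be the round groups of Theorem~\ref{T:approx}. We show that $G=G_n$ works for all large $n$.

Property (i) follows by taking $t=0$ in Theorem~\ref{T:approx}.

Any two Schottky groups of the same rank are quasiconformally conjugate, and in each rank there is one with critical exponent less than $1$. So there are a $\Gamma$-invariant $\mu$ and a number $t\in(0,1)$ with $d(t)<1$. For this choice, $\limsup_nd_n(t)\le\delta_0<\delta_*$. This proves (ii).

For (iii), take instead the coefficient $\mu$ of Lemma~\ref{L:Schottky}. Since $d(0)>\delta_0$, we have $d_n(t)\to d(t)$ for all real $t$ near $0$. The functions $u_n:=1/d_n$ are real-analytic. By Theorem~\ref{T:Sullivan} and \cite[Theorem~1.4]{FRY23}, they are also inf-harmonic on $\DD$. Hence, by a normal-family argument, there are positive harmonic functions $h_n\ge u_n$ on $\DD$ with $h_n(0)=u_n(0)$. Necessarily $\nabla h_n(0)=\nabla u_n(0)$.

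Suppose that $\nabla u_n(0)=0$ for infinitely many $n$. A subsequence of the corresponding $h_n$ converges locally uniformly to a harmonic function $h$ with $\nabla h(0)=0$. For real $t$ near $0$ we have $h(t)\ge1/d(t)$, with equality at $t=0$. This forces $d'(0)=0$, contrary to Lemma~\ref{L:Schottky}. So (iii) holds for all large $n$.
\end{proof}

\section{Two open problems}\label{S:conclusion}

Theorem~\ref{T:distortion} has the correct order of growth in $K$. However, when $\delta(\Gamma)$ is very close to $2$ and $K$ is moderate, Astala's inequality is better. It is natural to ask for a single estimate that contains both, up to a constant.

\begin{question}
In the setting of Theorem~\ref{T:distortion}, is it true that, for $K\ge2$,
\[
\frac1{2-\delta(\Gamma')}\le C\log K\,\Bigl(\frac1{2-\delta(\Gamma)}+\log K\Bigr)?
\]
\end{question}

The manifolds in Theorem~\ref{T:round} are complicated, and our argument says nothing about any particular small example. A round group is certainly a critical point of the dimension if its symmetries fix no non-zero tangent vector to the deformation space. We know of no other reason for this to happen.

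\begin{question}
Which round groups are critical points of the dimension of the limit set, and which of them minimize it?
\end{question}

\end{document}
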